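\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{mathptmx}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Tw}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Diff}{Diff}
\numberwithin{equation}{section}

\begin{document}
\title{Which manifolds carry uniformly rigid systems?}
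\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniform rigidity, a property which makes all closed subsets recurrent, on compact manifolds. We prove that every compact connected smooth manifold of dimension at least three carries a volume-preserving, weakly mixing $C^\infty$ flow whose time-$q$ maps converge to the identity in the $C^\infty$ topology along a sequence of integers $q\to\infty$. No circle action is assumed, and such a flow can be confined to any prescribed connected open set.

It follows that Newman's theorem on periodic homeomorphisms fails for uniformly rigid diffeomorphisms in every dimension at least three. Combined with known results on surfaces, this shows that a compact connected manifold admits a non-periodic uniformly rigid homeomorphism if and only if it is neither an arc nor a surface of negative Euler characteristic.
\end{abstract}

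\maketitle

\section{Introduction}

By a \textit{topological dynamical system} (t.d.s.) we mean here a compact metric space $X$ together with a homeomorphism $T\colon X\to X$. It is \textit{uniformly rigid} if $T^{q_k}\to\id$ uniformly for some $q_k\to\infty$. This is the strongest of the notions of rigidity considered by Glasner and Maon \cite{GM89}, which refine the pointwise recurrence studied by Katznelson and Weiss \cite{KW81}. Li, Oprocha, Ye and Zhang \cite{LOYZ} characterized it through the hyperspace $K(X)$ of closed subsets: $(X,T)$ is uniformly rigid exactly when every finite tuple of closed sets is recurrent, whereas it is equicontinuous exactly when every closed set is a minimal point of $K(X)$. Rigidity places strong restrictions on the dynamics. For instance, Hochman \cite{Hoc24} proved that the recurrence of all pairs of points already forces zero entropy.

\medskip
The present paper asks what restrictions it places on the space. For manifolds this is an old subject, in which uniformly rigid maps are usually called \textit{recurrent}. The model is Newman's theorem \cite{New31}: a periodic homeomorphism of a connected manifold which fixes a non-empty open set pointwise is the identity. Related questions about the iterates of maps of a ball were studied by Cohen and Hachigian \cite{CH67,Hac68}. In dimension two uniformly rigid maps share the main restrictions of periodic ones. Oversteegen and Tymchatyn \cite{OT90}, answering a question of Edwards, showed that a uniformly rigid homeomorphism of the Euclidean plane is periodic. The main ingredient is that a uniformly rigid homeomorphism of the disc fixing the boundary pointwise is the identity. Kolev and P\'erou\`eme \cite{KP98} proved that every uniformly rigid homeomorphism of a compact surface of negative Euler characteristic is periodic, a result announced for closed orientable surfaces by Ker\'ekj\'art\'o in 1935. So a compact connected surface has a non-periodic uniformly rigid homeomorphism only if it has a non-trivial circle action.

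\medskip
In all dimensions, a circle action yields many uniformly rigid maps by the method of Anosov and Katok \cite{AK70,FH77,FK04}; see also \cite{GM89,FO92}. Ergodic examples on the ball can be carried over to any manifold once they are made flat at the boundary \cite{Kat79}, but the usual flattening slows the rotation down and gives up uniform rigidity. Two questions remain. Does Newman's theorem hold for uniformly rigid maps in dimension at least three? Can a manifold with no circle action, such as a closed hyperbolic manifold, carry a non-periodic uniformly rigid map? We refer to Ginzburg and G\"urel \cite{GG19} for a discussion of such maps under the name \textit{approximate identities}, and to \cite{AS26} for recent work on the Hamiltonian case. To our knowledge neither question had been answered in any dimension $n\ge3$, even for homeomorphisms.

\medskip
We answer both, in all these dimensions and in the smooth category. Our main result (see Theorem~\ref{main}) is that \textit{every connected open subset $U$ of the interior of a compact smooth manifold of dimension at least three supports a volume-preserving $C^\infty$ flow which is weakly mixing on $U$ and satisfies $\Phi_{q_k}\to\id$ in the $C^\infty$ topology}. The times $q_k$ can be taken in any given infinite set of positive integers. Taking for $U$ a ball, we see that Newman's theorem and the theorem of Oversteegen and Tymchatyn both fail for uniformly rigid diffeomorphisms of $\R^n$, $n\ge3$ (see Corollary~\ref{newman}). Taking for $U$ the whole interior, we get on every compact connected smooth manifold of dimension at least three a t.d.s. whose hyperspace is weakly mixing and uniformly rigid (see Corollary~\ref{hyper}). We also obtain the complete list of compact manifolds with a non-periodic uniformly rigid homeomorphism (see Theorem~\ref{class}).

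\medskip
The proof replaces the circle action by \textit{twists} of a solid torus, that is, compactly supported flows which move along parallel circles at different speeds. A non-trivial twist is not uniformly rigid. We show, however, that an arbitrarily small perturbation turns it into a conjugate of a very slow twist, and that the perturbed flow comes back close to the identity at a prescribed large time (see Proposition~\ref{key}). The perturbation is built from a loop of diffeomorphisms of a cube whose velocity is constant on a given compact set (see Proposition~\ref{loop}).

The framework around these two propositions is classical. Approximation by conjugation and the realization of permutations of cubes by diffeomorphisms come from \cite{AK70}. The Baire category form of the method comes from \cite{FH77} and was used for uniform rigidity in \cite{GM89}. Stretching by a large shear is a standard source of weak mixing \cite{FS05}. The cancellation of a twist against a reversed copy in Proposition~\ref{loop} is in the spirit of Wilson's plugs \cite{Wil66}.

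\section{Preliminaries}

We write $\N$ for the positive integers, $\T=\R/\Z$, and $\lambda$ for Lebesgue measure. Smooth means $C^\infty$. Manifolds have positive dimension, and compact manifolds may have boundary. An integer $n\ge3$ is fixed, and we put
$$Y=(0,1)^{n-1},\qquad N=\T\times Y.$$
Points of $N$ are written $(x,y)$ with $y=(y_1,\dots,y_{n-1})$. The coordinate vector fields of $x$ and $y_1$ are $\partial_x$ and $\partial_1$, and $e_1=(1,0,\dots,0)\in\R^{n-1}$. Cubes have edges parallel to the axes.

\subsection{Rigidity and hyperspace}

For a t.d.s. $(X,T)$, let $K(X)$ be the space of non-empty closed subsets of $X$ with the Hausdorff metric, and let $T_K(A)=T(A)$. The first two items below are \cite[Theorem 3.4 and Corollary 5.3]{LOYZ}, in the numbering of the arXiv version. The third is from \cite{BS75}.

\begin{lem}\label{known}
Let $(X,T)$ be a t.d.s.
\begin{enumerate}
\item $(X,T)$ is equicontinuous if and only if every point of $K(X)$ is minimal.
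\item $(X,T)$ is uniformly rigid if and only if $(K(X),T_K)$ is uniformly rigid, if and only if every point of $K(K(X))$ is recurrent.
\item $(X,T)$ is topologically weakly mixing if and only if $(K(X),T_K)$ is.
\end{enumerate}
\end{lem}

\subsection{Flows and weak mixing}

Let $M$ be a compact smooth manifold. A \textit{smooth measure} on $M$ is one with a positive smooth density. The smooth vector fields on $M$ form a Fr\'echet space. A field $Z$ which vanishes on $\partial M$ generates a flow $(\Phi^Z_t)_{t\in\R}$, and for fixed $t$ the map $Z\mapsto\Phi_t^Z$ is continuous for the $C^\infty$ topologies. For a diffeomorphism $h$ we have $\Phi_t^{h_*Z}=h\circ\Phi^Z_t\circ h^{-1}$. We fix a metric $d_\infty$ inducing the $C^\infty$ topology on the diffeomorphisms of $M$.

\begin{lem}\label{wm}
Let $(\Phi_t)$ be a continuous flow on $M$ preserving a probability measure $\nu$. Let $f_1,f_2,\dots$ span a dense subspace of the space $L^2_0(\nu)$ of functions of mean zero. If there are times $t_k$ with $\int (f_i\circ\Phi_{t_k})f_j\,d\nu\to0$ for all $i,j$, then $\Phi_t$ is weakly mixing with respect to $\nu$ for every $t\neq0$.
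\end{lem}

\begin{proof}
The operators $f\mapsto f\circ\Phi_{t_k}$ tend weakly to zero on $L^2_0(\nu)$, so the flow has no eigenfunction there. Hence its spectral measures have no atoms. Those of $\Phi_t$ are their images under the countable-to-one map $a\mapsto e^{iat}$, so they have no atoms either.
\end{proof}

\subsection{Volume-preserving diffeomorphisms}

If $\Omega$ is $N$ or an open subset of $\R^{n-1}$, we denote by $\D(\Omega)$ the group of smooth, compactly supported, volume-preserving diffeomorphisms of $\Omega$. We need three classical facts: the disc theorem \cite{Pal60} (see also \cite[Chapter 8]{Hir76}), Moser's theorem \cite{Mos65} in its compactly supported form, and the theorem of Greene and Shiohama \cite{GS79}.

\begin{lem}\label{classical}
Let $\Omega$ be a connected oriented smooth manifold without boundary, and let $\omega_0,\omega_1$ be positive volume forms on it.
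\begin{enumerate}
\item If $j_0,j_1$ are orientation-preserving smooth embeddings into $\Omega$ of the closed ball of dimension $\dim\Omega$, then $h\circ j_0=j_1$ for some compactly supported diffeomorphism $h$.
\item If $\omega_1-\omega_0$ has compact support and integral zero, then $h^*\omega_1=\omega_0$ for some compactly supported diffeomorphism $h$.
\item If $\int\omega_0=\int\omega_1<\infty$, then $h^*\omega_1=\omega_0$ for some diffeomorphism $h$.
\end{enumerate}
\end{lem}

The next two lemmas are standard consequences. We include their short proofs.

\begin{lem}\label{ext}
Let $\Omega\subset\R^{n-1}$ be open and connected, and let $\Omega'\subset\Omega$ be a union of finitely many disjoint open cubes. Let $h\colon\Omega'\to\Omega$ be a smooth embedding which preserves orientation and volume. For every compact $Q\subset\Omega'$ there is $\rho\in\D(\Omega)$ which agrees with $h$ near $Q$.
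\end{lem}

\begin{proof}
In each cube choose smoothly embedded closed balls $D_i\subset\operatorname{int}D_i'$ with $Q\subset D=\bigcup_iD_i$. As $n-1\ge2$, the complement in $\Omega$ of finitely many disjoint such balls is connected. We may therefore apply Lemma~\ref{classical}(1) to one ball after another, each time in the complement of the images of the earlier balls. This gives a compactly supported diffeomorphism $\rho_0$ of $\Omega$ equal to $h$ on $\bigcup_iD'_i$.

Let $\omega$ be the standard volume form. The form $\rho_0^*\omega-\omega$ has integral zero and compact support in the connected manifold $\Omega\setminus D$. By Lemma~\ref{classical}(2) there is a diffeomorphism $\rho_1$, compactly supported in $\Omega\setminus D$, with $\rho_1^*\rho_0^*\omega=\omega$. Take $\rho=\rho_0\circ\rho_1$.
\end{proof}

\begin{lem}\label{chart}
Let $U$ be a connected smooth $n$-manifold without boundary, with a smooth probability measure $\mu$. There are an open set $O\subset U$ with $\mu(O)=1$ and a diffeomorphism $N\to O$ carrying $\lambda$ to $\mu$.
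\end{lem}

\begin{proof}
Choose a complete Riemannian metric on $U$ and a point of $U$. The cut locus of this point is closed and null. Its complement is diffeomorphic to an open star-shaped subset of $\R^n$, hence to $\R^n$. Remove from this copy of $\R^n$ a linear subspace of codimension two. What is left is an open set $O$ of full measure, diffeomorphic to $(\R^2\setminus\{0\})\times\R^{n-2}$ and so to $N$. Now apply Lemma~\ref{classical}(3).
\end{proof}

\section{Loops of diffeomorphisms}

In this section we construct a periodic motion of the cube $Y$ which, seen through a fixed compact window, is a translation at unit speed at all times. The first step is to close up the translation to a circle action.

\begin{lem}\label{circle}
For every compact $Q_0\subset Y$ there is a smooth volume-preserving flow $(R_t)$ on $Y$ with $R_1=\id$ whose generator equals $\partial_1$ near $Q_0$.
\end{lem}

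\begin{proof}
Let $B$ be the product of the open disc of area one centred at $0\in\mathbb{C}$ and $(0,1)^{n-3}$. The embedding
$$\iota\colon Y\to B,\qquad \iota(y)=\big(\sqrt{y_2/\pi}\;e^{-2\pi iy_1},\,y_3,\dots,y_{n-1}\big)$$
preserves orientation and volume. It carries $\partial_1$ to the generator of the rotation $z\mapsto e^{-2\pi it}z$ of the disc factor. By Lemma~\ref{classical}(3) there is a diffeomorphism $h\colon B\to Y$ preserving orientation and volume. By Lemma~\ref{ext} some $\rho\in\D(Y)$ agrees with $h\circ\iota$ near $Q_0$. Then $h'=\rho^{-1}\circ h\colon B\to Y$ is a volume-preserving diffeomorphism with $h'\circ\iota=\id$ near $Q_0$. Let $(R_t)$ be the rotation transported by $h'$.
\end{proof}

If we cut this action off near the boundary of $Y$, one full turn leaves a twist behind. We cancel the twist by a second turn in the opposite direction, conjugated so that it still passes through the window in the direction $e_1$.

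\begin{prop}\label{loop}
For every compact $Q\subset Y$ there are a compact set $Q^+$ with $Q\subset Q^+\subset Y$ and a smooth family $(w_u)_{u\in\R}$ in $\D(Y)$ such that for all $u\in\R$:
\begin{enumerate}
\item $w_u$ is the identity outside $Q^+$;
\item $w_{u+2}=w_u$;
\item the vector field $V_u=(\partial_uw_u)\circ w_u^{-1}$ equals $\partial_1$ on $Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a closed cube $Q_0\subset Y$ concentric with $Y$ and $\delta\in(0,1/2)$ such that
\begin{equation}\label{window}
Q+[-\delta,\delta]\,e_1\subset\operatorname{int}Q_0 .
\end{equation}
Let $(R_t)$ be given by Lemma~\ref{circle} for $Q_0$, and let $E$ be its generator. The half-turn
$$J(y)=(1-y_1,\,1-y_2,\,y_3,\dots,y_{n-1})$$
preserves orientation and volume, maps $Q_0$ onto itself, and satisfies $J_*\partial_1=-\partial_1$. By Lemma~\ref{ext} there is $\sigma\in\D(Y)$ equal to $J$ near $Q_0$.

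The union of the $R$-orbits through $Q_0\cup\supp\sigma$ is compact. Take a function in $C_c^\infty(Y)$ equal to $1$ on this union and average it over the circle action. We obtain an $R$-invariant $\chi\in C_c^\infty(Y)$ with $\chi=1$ on $Q_0\cup\supp\sigma$. Put
$$Q^+=\supp\chi,\qquad F=\chi E,\qquad F'=-\sigma_*F .$$
The fields $F$ and $F'$ are divergence-free and supported in $Q^+$, and both equal $\partial_1$ on $Q_0$. Their flows are, respectively,
$$\alpha_t(y)=R_{t\chi(y)}(y),\qquad \beta_t=\sigma\circ\alpha_{-t}\circ\sigma^{-1}.$$
Since $R_1=\id$, the map $\alpha_1$ fixes $\supp\sigma$ pointwise, and so it commutes with $\sigma$. Therefore
\begin{equation}\label{cancel}
\beta_j=\alpha_{-j}\quad\text{for all } j\in\Z.
\end{equation}

Choose a smooth non-decreasing function $a\colon\R\to\R$ with $a(u+2)=a(u)+1$ for all $u$ and $a(u)=u$ on $[\delta,1-\delta]$. On $[1-\delta,2+\delta]$ its values lie in $[1-\delta,1+\delta]$. Thus for every $u$ either $a'(u)=1$, or $a(u)$ is within $\delta$ of an integer. Define
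$$w_u=\beta_{a(u)}\circ\alpha_{u-a(u)}.$$
Property (1) is clear. By \eqref{cancel},
$$w_{u+2}=\beta_{a(u)}\circ\beta_1\circ\alpha_1\circ\alpha_{u-a(u)}=w_u,$$
which is (2). Differentiating in $u$ gives
$$V_u=a'(u)\,F'+\big(1-a'(u)\big)\,(\beta_{a(u)})_*F .$$
If $a'(u)=1$, then $V_u=F'=\partial_1$ on $Q$. Otherwise write $a(u)=j+r$ with $j\in\Z$ and $|r|\le\delta$. By \eqref{cancel},
$$(\beta_{a(u)})_*F=(\beta_r)_*(\alpha_{-j})_*F=(\beta_r)_*F .$$
By \eqref{window}, near $Q$ the map $\beta_{-r}$ is the translation by $-re_1$ and takes values in $Q_0$, where $F=\partial_1$. Hence $(\beta_r)_*F=\partial_1$ on $Q$, and (3) holds in this case too.
\end{proof}

\begin{rem}
Proposition~\ref{loop} is false when $Y$ is an interval and $Q$ is non-empty, since a point which has crossed $Q$ from left to right can never return. This is why the construction requires $n\ge3$.
\end{rem}

\section{Uniform rigidity}\label{sec:rigid}

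In this section and the next, $M$ is a compact smooth $n$-manifold with a smooth measure $\mu$, and $U\subset M\setminus\partial M$ is a non-empty connected open set. We normalize $\mu(U)=1$. Using Lemma~\ref{chart} we identify $(N,\lambda)$ with an open subset of $U$ of full measure. Compactly supported vector fields and diffeomorphisms of $N$ are extended to $M$ by zero and by the identity, respectively.

\begin{de}
A \textit{twist} is a vector field $b(y)\,\partial_x$ on $N$, where $b=\partial_1\Theta$ for some $\Theta\in C_c^\infty(Y)$. We put
$$\Tw=\{h_*Z\colon Z \text{ is a twist and } h\in\D(N)\},$$
and let $\A$ be the closure of $\Tw$ in the space of smooth vector fields on $M$.
\end{de}

The flow of $b\,\partial_x$ is $(x,y)\mapsto(x+tb(y),y)$. The space $\A$ is non-empty and completely metrizable. Each $Z\in\A$ vanishes on $M\setminus N$ and generates a $\mu$-preserving flow. For $h\in\D(N)$, the map $h_*$ is a homeomorphism of $\A$ which preserves $\Tw$.

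The following exact identity is the main step of the paper.

\begin{prop}\label{key}
Let $Q\subset Y$ be compact. There are a twist $\psi\,\partial_x$ with $\psi=1$ on $Q$, and compactly supported smooth vector fields $W_m$ on $N$, $m\in\N$, with
\begin{equation}\label{Wm}
W_m=\partial_x+2m\,\partial_1\quad\text{on }\T\times Q,
\end{equation}
which have the following property. For all $\Theta\in C_c^\infty(Y)$ supported in $Q$, all $m\in\N$ and all $\ep>0$, the field
$$Z=(\partial_1\Theta)\,\partial_x+\ep W_m$$
satisfies:
\begin{enumerate}
\item $Z=H_*(\ep\psi\,\partial_x)$ for some $H\in\D(N)$, and in particular $Z\in\Tw$;
\item $\Phi^Z_{1/(m\ep)}=\tau_m$, where $\tau_m(x,y)=(x+\psi(y)/m,\,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $Q^+$, $w_u$ and $V_u$ from Proposition~\ref{loop}. Choose $\Psi\in C_c^\infty(Y)$ equal to $y_1$ near $Q^+$, and put $\psi=\partial_1\Psi$. Then $\psi=1$ on $Q^+$. Since $w_u$ has period $2$, the formula
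$$L(x,y)=\big(x,\,w_{2mx}(y)\big)$$
defines an element of $\D(N)$. It preserves $\T\times Q^+$, is the identity elsewhere, and commutes with the translation $x\mapsto x+1/m$. Let $W_m=L_*(\psi\,\partial_x)$. Explicitly,
$$W_m(x,y)=\psi(y)\,\partial_x+2m\,V_{2mx}(y),$$
so \eqref{Wm} follows from Proposition~\ref{loop}(3).

For $c\in\R$ consider the shear $A_c\in\D(N)$ given by
$$A_c(x,y)=\big(x+c\,\Theta(y),\,y\big).$$
It preserves $\T\times Q$, and its derivative sends $\partial_x$ to $\partial_x$ and $\partial_1$ to $\partial_1+c(\partial_1\Theta)\partial_x$. By \eqref{Wm}, on $\T\times Q$ we have
\begin{equation}\label{shear}
(A_c)_*W_m=W_m+2mc\,(\partial_1\Theta)\,\partial_x .
\end{equation}
On the open set $N\setminus(\T\times Q)$ we have $A_c=\id$ and $\partial_1\Theta=0$. So \eqref{shear} holds on all of $N$. Taking $c=1/(2m\ep)$ and $H=A_c\circ L$, we get
$$H_*(\ep\psi\,\partial_x)=\ep\,(A_c)_*W_m=\ep W_m+(\partial_1\Theta)\,\partial_x=Z .$$
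This proves (1).

By (1), $\Phi^Z_{1/(m\ep)}=H\circ\tau_m\circ H^{-1}$. The map $\tau_m$ commutes with $A_c$, as both add a function of $y$ to $x$. It also commutes with $L$. Indeed, both maps preserve $\T\times Q^+$; on this set $\tau_m$ is the translation by $1/m$, and off this set $L$ is the identity. Hence $H\circ\tau_m\circ H^{-1}=\tau_m$, which is (2).
\end{proof}

Note that $\psi$ depends on neither $m$ nor $\ep$, and that $W_m$ does not depend on $\ep$. We can therefore make the return close to the identity first, and make the perturbation small afterwards.

\begin{thm}\label{rigid}
Let $S\subset\N$ be infinite. For every $Z$ in a dense $G_\delta$ subset of $\A$ there are $q_k\in S$ with $q_k\to\infty$ and $d_\infty(\Phi^Z_{q_k},\id)\to0$.
\end{thm}

\begin{proof}
For $k\in\N$ the set
$$\mathcal{R}_k=\{Z\in\A\colon d_\infty(\Phi^Z_q,\id)<1/k\ \text{ for some } q\in S \text{ with } q\ge k\}$$
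is open. By the Baire theorem it suffices to show that its closure contains $\Tw$.

Let $Z_0=h_*\big((\partial_1\Theta)\partial_x\big)\in\Tw$, and apply Proposition~\ref{key} with $Q=\supp\Theta$. As $m\to\infty$ we have $\tau_m\to\id$ in the $C^\infty$ topology. Fix $m$ with $d_\infty(h\circ\tau_m\circ h^{-1},\id)<1/k$. For $q\in S$ put
$$Z_q=Z_0+\frac1{mq}\,h_*W_m .$$
By Proposition~\ref{key} with $\ep=1/(mq)$, we have $Z_q\in\Tw$ and $\Phi^{Z_q}_q=h\circ\tau_m\circ h^{-1}$. Thus $Z_q\in\mathcal{R}_k$ for $q\ge k$, and $Z_q\to Z_0$ as $q\to\infty$.
\end{proof}

The non-zero fields form a non-empty open subset of $\A$. So Theorem~\ref{rigid} already gives non-trivial uniformly rigid flows which are the identity outside $U$.

\section{Weak mixing}

We now show that a generic flow from $\A$ is also weakly mixing on $U$. Two mechanisms are combined: a permutation of small cubes decorrelates the $y$-coordinate, and a large shear decorrelates the $x$-coordinate. The first is provided by the next lemma, whose elementary proof is given in Appendix~\ref{app}. For an open cube $C\subset\R^{n-1}$ and $s>0$ we write
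$$C_s=\{y\in C\colon y+se_1\in C\}.$$

\begin{lem}\label{perm}
Let $C\subset\R^{n-1}$ be an open cube, let $g_1,\dots,g_k\colon C\to[-1,1]$ be measurable, and let $\delta>0$. There are $s>0$ and $\rho\in\D(C)$ such that $\lambda(C\setminus C_s)<\delta$ and, for all $i,j\le k$,
$$\left|\int_{C_s}g_i\big(\rho(y+se_1)\big)\,g_j\big(\rho(y)\big)\,dy-\frac1{\lambda(C)}\int_Cg_i\int_Cg_j\right|<\delta .$$
\end{lem}

\begin{prop}\label{mix}
Let $C$ be an open cube with $\ol{C}\subset Y$ and $\eta=\lambda(Y\setminus C)\le1/2$. Let $b\,\partial_x$ be a twist with $b$ constant on $C$. Let $G_1,\dots,G_k\colon N\to[-1,1]$ be measurable with mean zero. Then every neighborhood of $b\,\partial_x$ contains a field $Z\in\Tw$ such that, for some $t>0$,
$$\left|\int_N (G_i\circ\Phi^Z_t)\,G_j\,d\lambda\right|<4\eta\quad\text{for all } i,j\le k.$$
\end{prop}

\begin{proof}
For a function $G$ on $N$ let $\widehat G(y)=\int_\T G(x,y)\,dx$. Each $\widehat G_i$ has mean zero on $Y$ and is bounded by $1$, so $|\int_C\widehat G_i|\le\eta$. Apply Lemma~\ref{perm} to the functions $\widehat G_i|_C$ with $\delta=\eta$, obtaining $s$ and $\rho$. Let $h(x,y)=(x,\rho(y))$, so that $h\in\D(N)$. Since $b$ is constant on $C$, we have $h_*(b\,\partial_x)=b\,\partial_x$. If a field $Z$ satisfies the conclusion for the functions $G_i\circ h$, then $h_*Z$ satisfies it for the $G_i$. We may thus replace $G_i$ by $G_i\circ h$. As $\eta^2/(1-\eta)\le\eta$, we then have
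\begin{equation}\label{ysmall}
\lambda(Y\setminus C_s)<2\eta,\qquad
\left|\int_{C_s}\widehat G_i(y+se_1)\,\widehat G_j(y)\,dy\right|<2\eta .
\end{equation}

Write $b=\partial_1\Theta$ with $\Theta\in C_c^\infty(Y)$. Choose $\zeta\in C_c^\infty(Y)$ with $\zeta(y)=y_1^2$ on $C$, and put $\Theta_\kappa=\Theta+\kappa\zeta$ for $\kappa>0$. Apply Proposition~\ref{key} with $Q=\supp\Theta\cup\supp\zeta\cup\ol{C}$ and $m=1$. The fields
$$Z=Z_{\kappa,\ep}=(\partial_1\Theta_\kappa)\,\partial_x+\ep W_1$$
belong to $\Tw$ and tend to $b\,\partial_x$ as $\kappa,\ep\to0$. It suffices to show that, for fixed $\kappa>0$ and all small $\ep$, they satisfy the required inequality at the time $t=s/(2\ep)$.

By \eqref{Wm}, $Z=(\partial_1\Theta_\kappa+\ep)\,\partial_x+2\ep\,\partial_1$ on $\T\times C$. If $y\in C_s$, the segment from $y$ to $y+se_1$ lies in $C$, and we can integrate along it:
\begin{align*}
\Phi^Z_t(x,y)&=\Big(x+\frac s2+\frac{\Theta_\kappa(y+se_1)-\Theta_\kappa(y)}{2\ep},\ y+se_1\Big)\\
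&=\Big(x+c_\ep+\frac{\kappa s}{\ep}\,y_1,\ y+se_1\Big).
\end{align*}
Here $c_\ep$ does not depend on $(x,y)$, because $\partial_1\Theta$ is constant on $C$. We claim that for all $G,G'\in L^2(N)$,
\begin{equation}\label{RL}
\lim_{\ep\to0}\int_{\T\times C_s}(G\circ\Phi^Z_t)\,G'\,d\lambda=\int_{C_s}\widehat G(y+se_1)\,\widehat{G'}(y)\,dy .
\end{equation}
The integrals on both sides are bilinear in $(G,G')$ and bounded by $\|G\|_2\|G'\|_2$. So it is enough to take $G=e^{2\pi ilx}g(y)$ and $G'=e^{2\pi il'x}g'(y)$ with $l,l'\in\Z$ and $g,g'\in L^2(Y)$. If $l'\ne-l$, both integrals vanish. If $l=l'=0$, they are equal. If $l'=-l\neq0$, the right side is zero, and the integral on the left is
$$e^{2\pi ilc_\ep}\int_{C_s}g(y+se_1)\,g'(y)\,e^{2\pi il\kappa sy_1/\ep}\,dy,$$
which tends to zero by the Riemann--Lebesgue lemma. This proves \eqref{RL}.

The complement of $\T\times C_s$ contributes at most $\lambda(Y\setminus C_s)$ to the integral of $(G_i\circ\Phi^Z_t)G_j$. Hence \eqref{ysmall} and \eqref{RL} give
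$$\limsup_{\ep\to0}\left|\int_N (G_i\circ\Phi^Z_t)\,G_j\,d\lambda\right|<4\eta,$$
as required.
\end{proof}

\begin{thm}\label{generic-wm}
For every $Z$ in a dense $G_\delta$ subset of $\A$ and every $t\neq0$, the map $\Phi^Z_t$ is weakly mixing with respect to $\mu|_U$.
\end{thm}

\begin{proof}
Choose compactly supported continuous functions $f_i\colon N\to[-1,1]$, $i\in\N$, of mean zero which span a dense subspace of $L^2_0(N)$. For $k\in\N$ let $\mathcal{W}_k$ be the set of all $Z\in\A$ for which there is $t>0$ with
$$\left|\int_N(f_i\circ\Phi_t^Z)\,f_j\,d\lambda\right|<\frac1k\quad\text{for all } i,j\le k .$$
This set is open. By Lemma~\ref{wm} and the Baire theorem, it suffices to show that its closure contains $\Tw$.

Let $\mathcal{U}\subset\A$ be an open set containing $h_*\big((\partial_1\Theta)\partial_x\big)\in\Tw$. Choose an open cube $C$ with $\ol{C}\subset Y$ and $\lambda(Y\setminus C)<1/(4k)$. Apply Proposition~\ref{key} with $Q=\supp\Theta\cup\ol{C}$, $m=1$ and a small $\ep$. We find $H\in\D(N)$ such that
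$$(h\circ H)_*(\ep\psi\,\partial_x)\in\mathcal{U},$$
where $\psi=1$ on $C$. Now apply Proposition~\ref{mix} to the twist $\ep\psi\,\partial_x$ and the functions $G_i=f_i\circ h\circ H$, $i\le k$. It gives $Z\in\Tw$ so close to $\ep\psi\,\partial_x$ that $(h\circ H)_*Z\in\mathcal{U}$. Since $h\circ H$ preserves $\lambda$, the estimate in that proposition says that $(h\circ H)_*Z\in\mathcal{W}_k$.
\end{proof}

\section{Rigid systems on manifolds}

We can now prove the main result.

\begin{thm}\label{main}
Let $M$ be a compact smooth manifold of dimension at least three with a smooth measure $\mu$. Let $U\subset M\setminus\partial M$ be a non-empty connected open set, and let $S\subset\N$ be infinite. There is a $\mu$-preserving $C^\infty$ flow $(\Phi_t)$ on $M$ such that:
\begin{enumerate}
\item every point of $M\setminus U$ is fixed by the flow;
\item $\Phi_t$ is weakly mixing with respect to $\mu|_U$ for every $t\neq0$;
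\item $\Phi_{q_k}\to\id$ in the $C^\infty$ topology for some $q_1<q_2<\cdots$ in $S$.
\end{enumerate}
\end{thm}

\begin{proof}
The dense $G_\delta$ subsets of $\A$ given by Theorems~\ref{rigid} and~\ref{generic-wm} intersect. Take the flow of a field in their intersection.
\end{proof}

\begin{cor}\label{newman}
For every $n\ge3$ there is a volume-preserving $C^\infty$ diffeomorphism $T$ of $\R^n$ of infinite order which is the identity outside the open unit ball, and such that $T^{q_k}\to\id$ uniformly, together with all derivatives, for some $q_k\to\infty$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} to the closed ball $M$ of radius two and the open unit ball $U$, and extend $T=\Phi_1$ by the identity. It has infinite order because it is weakly mixing on $U$.
\end{proof}

For hyperspaces we obtain the following.

\begin{cor}\label{hyper}
Every compact connected smooth manifold $M$ of dimension at least three has a volume-preserving $C^\infty$ diffeomorphism $T$ such that $(K(M),T_K)$ is uniformly rigid and topologically weakly mixing. In particular all closed subsets of $M$ are recurrent, but not all of them are minimal points of $K(M)$.
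\end{cor}

\begin{proof}
Take $U=M\setminus\partial M$ in Theorem~\ref{main} and $T=\Phi_1$. Then $T$ is uniformly rigid, and it is weakly mixing for a measure of full support. So it is topologically weakly mixing, and hence not equicontinuous. Apply Lemma~\ref{known}.
\end{proof}

The next theorem answers the question in the title.

\begin{thm}\label{class}
Let $X$ be a compact connected topological manifold. The following statements are equivalent:
\begin{enumerate}
\item\label{c1} $X$ has a non-periodic uniformly rigid homeomorphism;
\item\label{c2} $X$ has a non-periodic homeomorphism for which every point of $K(K(X))$ is recurrent;
\item\label{c3} $X$ is neither an arc nor a surface of negative Euler characteristic.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of \eqref{c1} and \eqref{c2} is Lemma~\ref{known}(2).

If $T$ is a uniformly rigid homeomorphism of an arc, then $T^2$ is increasing and all its points are recurrent, so $T^2=\id$. By \cite[Corollary 4.2]{KP98}, a uniformly rigid homeomorphism of a compact surface of negative Euler characteristic is periodic. Thus \eqref{c1} implies \eqref{c3}.

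Assume \eqref{c3}. If $\dim X\le2$, then $X$ is a circle, sphere, projective plane, torus, Klein bottle, disc, annulus or M\"obius band. Each of these has an effective circle action, and any irrational element of the circle gives \eqref{c1}. If $\dim X\ge3$, place the map of Corollary~\ref{newman} in a chart homeomorphic to $\R^n$ and extend it by the identity.
\end{proof}

An element $T$ of a group is \textit{distorted} if it lies in a finitely generated subgroup in which the word length of $T^q$ is $o(q)$. Let $\Diff^\infty_0(M)$ be the group of smooth diffeomorphisms isotopic to the identity of a closed manifold $M$. Militon \cite[Th\'eor\`eme 1]{Mil10} proved that $T\in\Diff_0^\infty(M)$ is distorted whenever $\liminf_{q\to\infty} d_\infty(T^q,\id)=0$. Together with Theorem~\ref{main} this gives:

\begin{cor}
For every closed connected smooth manifold $M$ of dimension at least three, $\Diff^\infty_0(M)$ contains a distorted element which preserves volume and is weakly mixing.
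\end{cor}

\begin{rem}
\begin{enumerate}
\item On a closed oriented surface of genus at least two, every invariant probability measure of a distorted element of $\Diff_0^\infty$ is supported on its fixed points \cite{FH06}. So the last corollary fails in dimension two.
\item Theorem~\ref{main} applies to closed hyperbolic manifolds of dimension at least three, which have no non-trivial circle action \cite{CR70}.
\item Let $T$ be the map in Corollary~\ref{hyper}. The closure of $\{T^q\colon q\in\Z\}$ in the homeomorphism group is neither discrete nor compact. A locally compact group with a dense cyclic subgroup is discrete or compact, so this closure is not locally compact. Our examples therefore have no bearing on the Hilbert--Smith conjecture.
\end{enumerate}
\end{rem}

The flows constructed here fix every point of $M\setminus N$, and the construction relies on compactly supported perturbations. We do not know the answers to the following questions.

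\begin{prob}
Does some closed hyperbolic three-manifold have a minimal uniformly rigid homeomorphism?
\end{prob}

\begin{prob}
Does every closed real-analytic manifold of dimension at least three have a non-periodic, uniformly rigid, real-analytic diffeomorphism?
\end{prob}

\appendix

\section{The proof of Lemma~\ref{perm}}\label{app}

After rescaling $C$ and $\delta$ we may assume that $C=(0,1)^{p}$, where $p=n-1$.

\medskip
\noindent\textbf{Step 1: step functions.} Divide $C$ into $r=\ell^{p}$ congruent cubes $B_1,\dots,B_r$. For large $\ell$, each $g_i$ is within $\delta/8$ in $L^1$ of the function $\tilde g_i$ obtained by averaging $g_i$ over each $B_a$. We have $|\tilde g_i|\le1$ and $\int\tilde g_i=\int g_i$. For any $s>0$ and $\rho\in\D(C)$, the maps $\rho$ and $y\mapsto\rho(y+se_1)$ are injective and measure-preserving on $C_s$. Hence replacing the $g_i$ by the $\tilde g_i$ changes the integral over $C_s$ in the lemma by at most $\delta/4$.

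\medskip
\noindent\textbf{Step 2: a permutation.} Take an Eulerian circuit in the complete directed graph with loops on $\{1,\dots,r\}$. It is a cyclic word of length $r^2$ in which every ordered pair of letters occurs exactly once in consecutive positions. Each letter occurs $r$ times.

Let $\nu$ be a multiple of $r^2$ with $s=1/\nu<\delta/4$. Then $\lambda(C\setminus C_s)=s<\delta$. Divide $C$ into $\nu^{p}$ small cubes of side $s$. They form $\nu^{p-1}$ rows parallel to $e_1$. Label the cubes of each row, in order, by the word repeated $\nu/r^2$ times. Every label $a$ is used $\nu^{p}/r$ times, and this is also the number of small cubes in $B_a$. So there is a permutation of the small cubes which sends those labelled $a$ into $B_a$. Let $h$ realize it by a translation on each open small cube.

Read cyclically, each row contains every ordered pair of labels $\nu/r^2$ times in consecutive positions. So the sum of
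$$s^{p}\;\tilde g_i|_{B_{a'}}\;\tilde g_j|_{B_a}$$
over all cyclically consecutive pairs of cubes in all rows, with labels $(a,a')$, equals $\int g_i\int g_j$. Omitting the pair formed by the last and the first cube of each row changes this sum by at most $s$. What remains is an integral over $C_s$, and we obtain
$$\left|\int_{C_s}\tilde g_i\big(h(y+se_1)\big)\,\tilde g_j\big(h(y)\big)\,dy-\int_C g_i\int_C g_j\right|\le s<\frac\delta4 .$$

\medskip
\noindent\textbf{Step 3: smoothing.} By Lemma~\ref{ext} there is $\rho\in\D(C)$ equal to $h$ on a compact set of measure greater than $1-\delta/8$. Replacing $h$ by $\rho$ changes the last integrand by at most $2$, and only on a set of measure at most $\delta/4$. The total error from the three steps is less than $\delta/4+\delta/4+\delta/2=\delta$. This proves Lemma~\ref{perm}. \qed

\end{document}
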